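# Counting high-girth Steiner triple systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glock, Kühn, Lo and Osthus conjectured a formula for the number of Steiner triple systems of girth greater than $g$. Kwan, Sah, Sawhney and Simkin proved it as a lower bound. We show that the formula is true for $g=6$, as Bohman and Warnke conjectured, and false for every large $g$. For every $g$, it gives the number of *quasirandom* systems of girth greater than $g$. The same method counts intercalate-free Latin squares. It also determines the exponential rate of the probability that $G(n,p)$ is $H$-free throughout the critical window.

## 1. Results

An *Erdős configuration* is a triple system $F$ with $v(F)=e(F)+2\ge6$ in which every proper subsystem with at least two triples has $v\ge e+3$. Let $\mathcal F_g$ be the set of their isomorphism types on at most $g$ vertices. A Steiner triple system has girth greater than $g$ exactly when it is $\mathcal F_g$-free. Let $N_g(n)$ be the number of such systems on $[n]$, where $n\equiv1,3\pmod 6$.

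### Previous work

The number of all Steiner triple systems is $((1+o(1))n/e^2)^{n^2/6}$, by Keevash and Linial–Luria. Kwan, Sah, Sawhney and Simkin, in *High-girth Steiner triple systems* [KSSS], proved Erdős's existence conjecture and the bound
$$N_g(n)\ge\big((1+o(1))\,n\,e^{-2-a_g}\big)^{n^2/6},\qquad a_g=\sum_{F\in\mathcal F_g}\frac6{|\operatorname{Aut}F|}.\tag{1}$$
In their notation, $a_g=\sum_{j=6}^g\mathrm{erd}_j/(j-2)!$.

Delcourt and Postle have since extended the existence theorem to all Steiner systems. Glock, Joos, Kim, Kühn and Lichev proved analogues of (1) for conflict-free matchings.

Equality in (1) was conjectured by Glock, Kühn, Lo and Osthus, and for $g=6$ by Bohman and Warnke. The conjecture is repeated in [KSSS, §1.3]. The best upper bound I know has an unspecified positive constant in place of $a_g$, and comes from the methods of Kwan, Sah and Sawhney.

### New results

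A *kernel* is a symmetric measurable function $w:[0,1]^r\to[0,\infty)$. It is a *density* if $\int w=1$. Write
$$\operatorname{Ent}(w)=\int w\log w,\qquad t(F,w)=\int\prod_{e\in F}w(x_e),\qquad \|f\|_\square=\sup_{A_1,\dots,A_r}\Big|\int_{A_1\times\dots\times A_r}f\Big|.$$
Put $N=n^r/r!$ and divide $[0,1]^r$ into $n^r$ equal cells. For an $r$-set $T\subseteq[n]$, let $\chi_T$ be the density equal to $N$ on the $r!$ cells of $T$. For an $r$-graph $S$, put $W_S=|S|^{-1}\sum_{T\in S}\chi_T$.

A *profile* is a strictly positive kernel $W$ on $[0,1]^3$, constant on the cells of some fixed equipartition into intervals, with $\int W(x,y,z)\,dz=1$ for all $x,y$. Define
$$\Phi_g(W)=\operatorname{Ent}(W)+\sum_{F\in\mathcal F_g}\frac{6\,t(F,W)}{|\operatorname{Aut}F|},\qquad\text{so that }\Phi_g(1)=a_g .$$

**Theorem 1.** Fix $g\ge6$ and a profile $W$. If $\delta_n\to0$ sufficiently slowly, the number of Steiner triple systems $S$ on $[n]$ with girth greater than $g$ and $\|W_S-W\|_\square\le\delta_n$ is
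$$\big((1+o(1))\,n\,e^{-2-\Phi_g(W)}\big)^{n^2/6}.$$
The upper bound holds for every sequence $\delta_n\to0$.

**Theorem 2.** We have $N_6(n)=((1+o(1))\,n\,e^{-9/4})^{n^2/6}$. The number of Latin squares of order $n$ with no $2\times2$ subsquare is $((1+o(1))\,n\,e^{-9/4})^{n^2}$.

**Theorem 3.** There is $c>0$ such that, for every sufficiently large $g$,
$$N_g(n)\ge\big((1+o(1))\,n\,e^{-2-a_g+(cg)^g}\big)^{n^2/6}.$$
Moreover, for some $\delta=\delta(g)>0$, only an $e^{-\Omega(n^2)}$ fraction of these systems satisfy $\|W_S-1\|_\square\le\delta$.

The method also settles a problem on random graphs. A graph $H$ containing a cycle is *strictly 2-balanced* if $m_2(H)=\frac{e(H)-1}{v(H)-2}$ exceeds the same ratio for every proper subgraph on at least three vertices.

At $p=cn^{-1/m_2(H)}$, Janson, Łuczak and Ruciński found the order of $\log\mathbb P(G(n,p)\text{ is }H\text{-free})$. Jenssen, Perkins, Potukuchi and Simkin found its asymptotics for small $c$. We obtain them for all $c$. Put $\varphi(x)=x\log x-x+1$.

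**Theorem 4.** For strictly 2-balanced $H$, every $c>0$, and $p=cn^{-1/m_2(H)}$,
$$\lim_{n\to\infty}\frac{-\log\mathbb P(G(n,p)\text{ is }H\text{-free})}{n^2p/2}=\inf_{W}\Big\{\int\varphi(W)+\frac{2c^{e(H)-1}}{|\operatorname{Aut}H|}\,t(H,W)\Big\},$$
where $W$ ranges over kernels $[0,1]^2\to[0,1]$.

**Scope.** I do not determine the total $N_g(n)$ for $g\ge7$, or the first $g$ at which the conjecture fails. The account of work other than [KSSS] is from memory.

**Borrowed ideas.**

- Entropy with a random ordering comes from Radhakrishnan and Linial–Luria. Kozma and Samotij used relative entropy and conditioning for lower tails above the critical window.
- Passing to a spread link comes from Alweiss–Lovett–Wu–Zhang and Kupavskii–Zakharov.
- Equalized and reweighted random processes go back to Kahn, Kim and Johansson.
- Section 6 is in the spirit of the non-Sidorenko hypergraphs of Conlon, Lee and Sidorenko. Its tensor comes from the antisymmetric Werner state.

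## 2. A semicontinuity lemma

Write $w\wedge K=\min(w,K)$. For a density $w$ and $K>1$,
$$\int(w-K)_+\le\frac{\operatorname{Ent}(w)+1}{\log K}.\tag{2}$$
A hypergraph is *linear* if any two edges share at most one vertex.

**Lemma 5.** Given a linear $r$-graph $F$ and $K,C,\varepsilon>0$, there are $K',\delta>0$ with the following property. If $w,w'$ are random densities with $\mathbb E\operatorname{Ent}(w')\le C$ and $\mathbb E\|w-w'\|_\square\le\delta$, then
$$\mathbb E\,t(F,w'\wedge K')\ge\mathbb E\,t(F,w\wedge K)-\varepsilon.$$

*Proof.* Let $k=e(F)$ and choose $K=K_0\ll K_1\ll\dots\ll K_k=K'$. We change the factors of $t(F,w\wedge K)$ one at a time. At step $i$, the other factors lie in $[0,K_{i-1}]$.

First increase the $i$th factor to $w$. Then replace it by $w'$. Once the variables outside the $i$th edge are fixed, linearity makes each other factor a function of at most one variable. So this replacement costs at most $K_{i-1}^{k-1}\|w-w'\|_\square$.

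Finally truncate $w'$ at $K_i$. By (2), this costs at most $K_{i-1}^{k-1}(C+1)/\log K_i$ in expectation. Choose $\delta$ last. ∎

## 3. The upper bound

Fix $r\ge2$, $c>0$ and a finite family $\mathcal F$ of pairwise non-isomorphic linear $r$-graphs, each with at least three edges and no isolated vertices. Let $n^{1+c}\le m\le n^{r-c}$, and put
$$\tau=m/N,\qquad \mu_F=n^{v(F)}\tau^{e(F)}/|\operatorname{Aut}F|.$$
Assume that each $F\in\mathcal F$ satisfies
$$\mu_F=O(m),\qquad n^{v(F')}\tau^{e(F')}\ge n^cm\quad\text{for all }F'\subsetneq F\text{ with }e(F')\ge2.\tag{3}$$
In particular, no member of $\mathcal F$ contains another.

**Proposition 6.** Let $\mathcal S$ be a family of $\mathcal F$-free $r$-graphs on $[n]$ with $m$ edges, with $\log|\mathcal S|\ge m\log(N/m)-O(m)$. Put $\kappa=3$ if $r=3$ and all members are triangle decompositions of the same graph, and $\kappa=0$ otherwise. For each fixed $K$ there is a density $w$ such that
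$$\log|\mathcal S|\le m\Big(\log\frac{eN}m-\kappa-\operatorname{Ent}(w)\Big)-\sum_{F\in\mathcal F}\mu_F\,t(F,w\wedge K)+o(m).$$
Moreover, $w$ is pointwise at most $1+o(1)$ times a convex combination of the $W_S$ with $S\in\mathcal S$.

We reveal a random member of $\mathcal S$ one edge at a time. The conditional law of the next edge is a martingale. It loses entropy at least at the rate at which two independent samples from it are incompatible. We estimate that rate on a short time window, where the law barely moves, and use exchangeability to pass to the whole past.

*Proof.* Put $L=\log\log n$, $\delta=1/\log n$ and $b=\lceil\delta m\rceil$.

**Step 1: passing to a spread family.** Let $S$ be uniform in $\mathcal S$. Choose a maximal set $A$ of edges with $\mathbb P(A\subseteq S)\ge(L\tau)^{|A|}$. Counting all $m$-sets containing $A$ gives $\mathbb P(A\subseteq S)\le e^{O(m)}\tau^{|A|}$. Hence $|A|=o(m)$.

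From now on condition on $A\subseteq S$. Let $X_1,\dots,X_{m'}$ be a uniformly random ordering of $S\setminus A$, where $m'=m-|A|$. By maximality,
$$\mathbb P(B\subseteq S\setminus A)\le(L\tau)^{|B|}\quad\text{for every }B.\tag{4}$$
So for bounded $s$, distinct indices $a_1,\dots,a_s$ and any $r$-sets $T_1,\dots,T_s$,
$$\mathbb E\prod_{l\le s}\chi_{X_{a_l}}(T_l)\le(2L)^s.\tag{5}$$

**Step 2: the martingale.** For $0\le i<m'$ put
$$w_i=\mathbb E[\chi_{X_{i+1}}\mid X_1,\dots,X_i],\qquad D_i=\mathbb E\operatorname{Ent}(w_i).$$
By exchangeability, $X_{i+1}$ can be replaced here by any later $X_a$. Thus $(w_i)$ is a martingale, and $w_i$ depends only on the set $S_i=\{X_1,\dots,X_i\}$. It follows that
$$D_j-D_i=\mathbb E\,\mathrm{KL}(w_j\|w_i)\ge0\qquad(i\le j).\tag{6}$$

At least $\tau^{|A|}|\mathcal S|$ members of $\mathcal S$ contain $A$. By the chain rule, the logarithm of their number is $\sum_{i<m'}(\log N-D_i)-\log m'!$. Therefore
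$$\log|\mathcal S|\le m\log(eN/m)-\sum_{i<m'}D_i+o(m).\tag{7}$$
In particular $\sum D_i=O(m)$. Fix a small $\varepsilon>0$. Since the $D_i$ are nonnegative and nondecreasing, $D_i=O_\varepsilon(1)$ for $i\le(1-\varepsilon)m'$.

**Step 3: the cut structure is known at time $b$.** Average $\chi_{X_a}$ over the first $b$ indices, and separately over the last $b$ indices. Since $b/n\to\infty$, Hoeffding's inequality for sampling without replacement and a union bound over $2^{rn}$ boxes show that the two averages have expected cut distance $o(1)$.

For $b\le i\le m'-b$, condition on $X_1,\dots,X_i$. This fixes the first average, and the second has conditional mean $w_i$. Hence $\mathbb E\|w_i-w_b\|_\square=o(1)$.

Put $u_i=w_i\wedge L$ and $t_F=\mathbb E\,t(F,w_b\wedge K)$. Lemma 5 gives
$$\mathbb E\,t(F,u_i)\ge t_F-o(1)\qquad(b\le i\le(1-\varepsilon)m').\tag{8}$$

**Step 4: counting almost complete copies.** Let $k_0=\max_Fe(F)$. Call $j\in[\varepsilon m,(1-\varepsilon)m']$ *good* if $D_j-D_{j-k_0b}\le\sqrt\delta$. These differences sum to $O_\varepsilon(b)$, so all but $o(m)$ indices in this interval are good.

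Fix a good $j$ and put $i=j-k_0b$. By (6) and Pinsker's inequality,
$$\mathbb E\|u_a-u_i\|_2^2\le L\,\mathbb E\|w_a-w_i\|_1\le2L\delta^{1/4}\qquad(i\le a\le j).\tag{9}$$

Fix $F\in\mathcal F$ and any ordering $e_1,\dots,e_k$ of its edges. Define
$$\Lambda(f_1,\dots,f_k)=n^{-v(F)}\sum_{\psi:V(F)\hookrightarrow[n]}\ \prod_lf_l(\psi(e_l)).$$
Let $Z_l$ be the average of $\chi_{X_a}$ over the $l$th block of $b$ indices after $i$.

*Claim.* For $0\le s\le k-2$ and any random function $f$ on $r$-sets,
$$\mathbb E\,\Lambda(Z_1,\dots,Z_s,|f|,1,\dots,1)\le L^{O(1)}\big(\mathbb E\|f\|_2^2\big)^{1/2}.$$
The same holds with $|f|$ in any later slot.

To prove this, write the form as $\int|f|G$, where
$$G(T)=Nn^{-v(F)}\sum_{\psi(e_{s+1})=T}\ \prod_{l\le s}Z_l(\psi(e_l)).$$
Expand $\mathbb E\,G(T)^2$ over pairs $\psi,\psi'$ and indices $a_l,a_l'$ in block $l$. Group the terms by $J=\{l:a_l=a'_l\}$. A given $J$ occurs for at most a $b^{-|J|}$ fraction of the index choices.

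Such a term vanishes unless $\psi(e)=\psi'(e)$ for every edge $e$ of
$$F_J=\{e_l:l\in J\}\cup\{e_{s+1}\}.$$
By (5), the product of the $\chi$'s then has expectation at most $N^{|J|}(2L)^{2s}$. Hence
$$\mathbb E\,G(T)^2\le L^{O(1)}\sum_J(\delta\tau)^{-|J|}n^{r-v(F_J)}.$$
The summand for $J=\emptyset$ is 1. Every other summand is $o(1)$ by (3), because $F_J$ is a proper subgraph of $F$. Cauchy–Schwarz proves the claim. The argument for a later slot is identical.

Now consider $\Lambda(Z_1,\dots,Z_s,\cdot,\dots,\cdot)$ with its remaining arguments in $[0,L]$. By the claim and (9), replacing one argument $u_a$ by $u_i$ changes the expectation by $L^{O(1)}\delta^{1/8}=o(1)$.

For $a$ in block $s$, the functions $Z_1,\dots,Z_{s-1},u_i$ are determined by $X_1,\dots,X_{a-1}$. Given these variables, $\chi_{X_a}$ has mean $w_{a-1}\ge u_{a-1}$. Consequently
$$\mathbb E\,\Lambda(Z_1,\dots,Z_s,u_i,\dots,u_i)\ge\mathbb E\,\Lambda(Z_1,\dots,Z_{s-1},u_i,\dots,u_i)-o(1).$$
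Replace $u_j$ by $u_i$ twice, iterate the last inequality, and use (8). This gives
$$\mathbb E\,\Lambda(Z_1,\dots,Z_{k-2},u_j,u_j)\ge t_F-o(1).$$
Since $u_j$ is symmetric in $X_1,\dots,X_j$, exchangeability now gives
$$\mathbb E\,\Lambda(\chi_{X_{a_1}},\dots,\chi_{X_{a_{k-2}}},u_j,u_j)\ge t_F-o(1)\tag{10}$$
for *all* distinct $a_1,\dots,a_{k-2}\le j$.

**Step 5: incompatible pairs.** Given $S_j$, let $Y,Y'$ be independent samples from the law with density $w_j$. Let $\nu(T,T')$ count the copies $\mathcal E$ of members of $\mathcal F$ with $\mathcal E\setminus S_j=\{T,T'\}$ and $T\neq T'$.

Sum (10) over the indices and over the ordered choice of the last two edges of $F$. Writing $k=e(F)$, we obtain
$$\mathbb E\sum_{T,T'}\nu(T,T')\frac{u_j(T)u_j(T')}{N^2}\ge\sum_F\frac{\mu_F}{m^2}\,k(k-1)\Big(\frac jm\Big)^{k-2}t_F-o(1/m).\tag{11}$$

By (4), the same expectation with $\nu(\nu-1)$ in place of $\nu$ is at most
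$$\frac{L^{O(1)}}{m^2}\sum_{\mathcal E\ne\mathcal E',\ |\mathcal E\cap\mathcal E'|\ge2}\tau^{|\mathcal E\cup\mathcal E'|}=\frac{L^{O(1)}}{m^2}\,O(mn^{-c})=o(1/m),$$
where we used (3). Since $1_{\nu\ge1}\ge\nu-\nu(\nu-1)$, the right side of (11) is also a lower bound for $\mathbb P(\nu(Y,Y')\ge1)$.

Suppose $\kappa=3$. Each of the $3(m'-j)$ pairs still to be covered lies in $Y$ with probability exactly $1/(m'-j)$. So $Y$ and $Y'$ share a pair with probability
$$\frac3{m'-j}-2\,\mathbb P(Y=Y').$$
Since $w_j/N\le1/(m'-j)$, inequality (2) gives
$$\mathbb P(Y=Y')\le\frac{\tau^{-1/2}}N+\frac{\mathbb E\int(w_j-\tau^{-1/2})_+}{m'-j}=o(1/m).$$
By linearity, sharing a pair is disjoint from the event $\nu(Y,Y')\ge1$.

We may take $Y=X_{j+1}$. In either event, $w_{j+1}(Y')=0$. Jensen's inequality gives
$$\mathrm{KL}(w_{j+1}\|w_j)\ge-\log\Big(1-\int_{w_{j+1}=0}w_j\Big)\ge\int_{w_{j+1}=0}w_j.$$
Thus every good $j$ satisfies
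$$D_{j+1}-D_j\ge\frac\kappa{m'-j}+\sum_F\frac{\mu_F}{m^2}\,k(k-1)\Big(\frac jm\Big)^{k-2}t_F-o(1/m).$$

**Step 6: summation.** We have
$$\sum_iD_i\ge(m'-b)D_b+\sum_{j\text{ good}}(m'-1-j)(D_{j+1}-D_j).$$
Use $\int_0^1(1-x)k(k-1)x^{k-2}\,dx=1$ and let $\varepsilon\to0$. This gives
$$\sum_iD_i\ge\kappa m+\mathbb E\Big[m\operatorname{Ent}(w_b)+\sum_F\mu_F\,t(F,w_b\wedge K)\Big]-o(m).$$
Take for $w$ an outcome of $w_b$ at which the bracket is at most its mean, and apply (7). Finally, $w_b\le\frac m{m'-b}\mathbb E[W_S\mid S_b]$. ∎

In the applications we may assume the lower bound on $|\mathcal S|$, since otherwise the desired upper bound already holds. It implies $\operatorname{Ent}(w)=O(1)$, with a constant independent of $K$.

**Upper bound in Theorem 1.** Here $m=n(n-1)/6$ and $\tau\sim1/n$. Condition (3) holds with $c=1/2$, and $\mu_F\sim6m/|\operatorname{Aut}F|$.

The density $w$ from Proposition 6 satisfies $\|w-W\|_\square=o(1)$. Jensen's inequality on the cells of $W$ gives $\operatorname{Ent}(w)\ge\operatorname{Ent}(W)-o(1)$. For any $\varepsilon>0$ and large $K$, Lemma 5 gives $t(F,w\wedge K)\ge t(F,W)-\varepsilon$. The bound follows. ∎

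## 4. Proof of Theorem 2

The only member of $\mathcal F_6$ is the Pasch configuration, which has 24 automorphisms. So $a_6=1/4$. For a function $W$ on $[0,1]^3$, not necessarily symmetric, its Pasch density is
$$\operatorname{Pa}(W)=\int W(x,y,z)W(x,y',z')W(x',y,z')W(x',y',z).$$

**Lemma 7.** If $W\ge0$ and its three two-variable marginals are at most 1, then
$$\int\varphi(W)+\tfrac14\operatorname{Pa}(W\wedge3)\ge\tfrac14-\Big(1-\int W\Big).$$

*Proof.* Put $f=(W\wedge3)-1$ and $\eta=-\int f$. The two-variable marginals of $-f$, denoted $\alpha_{12},\alpha_{13},\alpha_{23}$, take values in $[0,1]$. Let $s_1,s_2,s_3$ be the squared $L^2$ norms of its one-variable marginals. Expanding,
$$\operatorname{Pa}(1+f)=1-4\eta+2(s_1+s_2+s_3)-4\int\alpha_{12}\alpha_{13}\alpha_{23}+\operatorname{Pa}(f).$$
Dropping one factor shows that the integral is at most each $s_i$. Cauchy–Schwarz, first in $x$ and $x'$ and then in the other variables, gives $|\operatorname{Pa}(f)|\le\|f\|_2^4$. Also $\operatorname{Pa}(1+f)\ge0$. Hence
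$$1-\operatorname{Pa}(W\wedge3)\le\min(1,\,4\eta+\|f\|_2^4)\le4\eta+\|f\|_2^2.$$

The standard bound $\varphi(x)\ge\frac{3(x-1)^2}{2(x+2)}$ gives $\varphi(x)\ge(x-1)^2/4$ on $[0,3]$. For $x\ge3$ we have $\varphi'(x)>1$. Therefore
$$\int\varphi(W)\ge\tfrac14\|f\|_2^2+\int(W-3)_+=\tfrac14\|f\|_2^2+\eta-\Big(1-\int W\Big).$$
Combining the two inequalities proves the lemma. ∎

Apply Proposition 6 with $K=3$ to all Pasch-free systems. The two-variable marginals of $w$ are at most $1+o(1)$. Lemma 7, applied to $w/(1+o(1))$, gives
$$\operatorname{Ent}(w)+\tfrac14\operatorname{Pa}(w\wedge3)\ge\tfrac14-o(1).$$
This is the upper bound matching (1).

A Latin square is a triangle decomposition of $K_{n,n,n}$, and its $2\times2$ subsquares are its Pasch configurations. Apply Proposition 6 on $3n$ vertices, with $m=n^2$, $N=\frac92n^3$ and $K=\frac{27}2$.

Let $W$ be $\frac29w$ restricted to rows × columns × symbols, with the domain rescaled to $[0,1]^3$. Then $\int W=1$, and its marginals are at most $1+o(1)$. We have $\operatorname{Ent}(w)=\operatorname{Ent}(W)+\log\frac92$, and the Pasch term equals $\frac{n^2}4\operatorname{Pa}(W\wedge3)$. Lemma 7 gives
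$$\log|\mathcal S|\le n^2\big(\log n-\tfrac94+o(1)\big).$$
The matching lower bound is due to Kwan, Sah, Sawhney and Simkin, *Substructures in Latin squares*. ∎

## 5. The lower bound in Theorem 1

We replace the initial random greedy process of [KSSS] by one that follows the profile $W$, and then apply their completion theorem.

### 5.1 Input from [KSSS]

Fix a sufficiently small $\beta>0$. For large admissible $n$, Section 11 of [KSSS] constructs the following.

- Sets $[n]=U_0\supseteq\dots\supseteq U_\ell$, with $\ell=O(1)$, $|U_1|\ge n^{1/2}$ and $|U_\ell|\ge n^{2\zeta}$ for a constant $0<\zeta<1/10$.
- An absorber graph $\Gamma$ on at most $n^\beta$ vertices, with no edge inside $U_1$, and its set $\mathcal B$ of absorber triples.

Let $\mathcal A_0$ consist of the triangles of $K_n-\Gamma$ that do not form a member of $\mathcal F_g$ with triples of $\mathcal B$. A *conflict* is a set of at least two triples of $\mathcal A_0$ that forms a member of $\mathcal F_g$ with zero or more triples of $\mathcal B$. Conflicts are linear.

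Write $e+u=e\cup\{u\}$. Below, $U$ denotes $U_i$ or $U_{i+1}$, where $0\le i<\ell$. We use three facts from [KSSS].

**(A)** (Lemmas 3.2 and 4.7, and the proof of Proposition 9.11.) The set $\mathcal A_0$ contains every triangle of $K_n-\Gamma$ that lies in $U_1$ or has a vertex outside $V(\Gamma)$. Each triple lies in $O(n^{k-2+\beta})$ conflicts of size $k$ that are not themselves Erdős configurations.

**(B)** (Corollary 3.8 with Lemmas 7.2, 8.2(1)–(3) and 8.3.) Let $\mathcal R$ contain each triple independently with probability $\lambda/n$, where $1\le\lambda\le n^\beta$. With probability $1-n^{-\omega(1)}$, the following hold for all $\mathcal I\subseteq\mathcal R$, all distinct $T,T'\notin\mathcal I$ and all pairs $e$.

1. For $s\ge1$, at most $n^{s-9/10}$ conflicts $\mathcal E$ contain $T,T'$ and have $|\mathcal E\setminus\mathcal I|=s+2$.
2. At most $n^{1/10}$ conflicts have $\mathcal E\setminus\mathcal I=\{T,e+u\}$ for some $u$ with $e+u\ne T$. If $e\subseteq U_i$, at most $\lambda^g|U|n^{-\zeta}$ of them have $u\in U$.
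3. At most $n^{1/10}$ pairs of conflicts have $\mathcal E\setminus\mathcal I=\{T,T^*\}$ and $\mathcal E'\setminus\mathcal I=\{T',T^*\}$ for some third triple $T^*$.

**(C)** (Proposition 10.6 and Theorem 4.1, applied as in Section 11.) Let $p=n^{-\gamma}$, where $\gamma>0$ is a sufficiently small constant, and fix $q>0$. Let $\mathcal I\subseteq\mathcal A_0$ be a random linear conflict-free system. Let $G$ be the graph of pairs of $K_n-\Gamma$ that it leaves uncovered. Let $\mathcal A\subseteq\mathcal A_0$ be a random set of triangles of $G$, each of which can be added to $\mathcal I$ without creating a conflict. Suppose the following.

1. For some constant $C$, all sets $\mathcal T$ of triples and all sets $E$ of pairs,
$$\mathbb P(\mathcal T\subseteq\mathcal I,\ E\subseteq G)\le(C/n)^{|\mathcal T|}(Cp)^{|E|}+n^{-\omega(1)}.$$
2. With high probability, for all $i$ and $U$, each vertex of $U_i$ has $(1+o(1))p|U|$ neighbours in $U$ in the graph $G$. Also, for each $Q\subseteq G[U_i]$ spanning at most four vertices, there are $(1+o(1))p^{v(Q)}q^{|Q|}|U|$ vertices $u\in U$ with $e+u\in\mathcal A$ for all $e\in Q$.

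Then with high probability $\mathcal I$ extends to a Steiner triple system of girth greater than $g$.

We also use Freedman's inequality in continuous time. If a martingale has jumps at most $J$ and predictable quadratic variation at most $v$, the probability that it ever deviates by $a$ is at most $2\exp(-a^2/(2v+2Ja))$.

### 5.2 The process

Take $\gamma$ small in terms of $g,\beta,\zeta$, and let $\widetilde O$ hide factors $p^{-O_g(1)}$. Put
$$\xi=p^6,\qquad \pi(t)=1-(1+\xi)t,$$
and define $t_*$ by $\pi(t_*)=p$.

For $T=\{x,y,z\}$ put $W_T=W(x/n,y/n,z/n)$. Summing over conflicts $\mathcal E$, define
$$d_{T,k}=\sum_{\mathcal E\ni T,\,|\mathcal E|=k}\ \prod_{T'\in\mathcal E-T}\frac{W_{T'}}n,\qquad \rho_T(t)=\xi t+\sum_kd_{T,k}t^{k-1},\qquad r_T(t)=\frac{W_Te^{\rho_T(t)}}{n\,\pi(t)^3}.$$
By (A), $d_{T,k}=O(1)$. So $r_T$ lies between $\Omega(1/n)$ and $O(p^{-3}/n)$.

Initially $\mathcal I=\emptyset$, the pairs of $K_n-\Gamma$ are *live*, and the triples of $\mathcal A_0$ are *unblocked*. Put
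$$P_e=\frac{1[e\text{ live}]}{\pi},\qquad B_T=1[T\text{ unblocked}]\,e^{\rho_T},\qquad y_T=\frac{W_T}nB_T\prod_{e\subset T}P_e\in\{0,r_T\}.$$
For distinct triples, write $T\sim T^*$ if some conflict has $\mathcal E\setminus\mathcal I=\{T,T^*\}$. Put $h_T=\sum_{T^*\sim T}y_{T^*}$.

There are three kinds of transition.

- A triple $T^*$ is *chosen* at rate $y_{T^*}$. Every $T\sim T^*$ becomes blocked, $T^*$ joins $\mathcal I$, and its pairs cease to be live.
- A live pair $e$ is *discarded* at rate $(1+\xi)/\pi-\sum_{T\supset e}y_T$. It ceases to be live but stays uncovered.
- An unblocked triple $T\notin\mathcal I$ is blocked at rate $\rho_T'-h_T$.

Thus $\mathcal I$ stays linear and conflict-free. A stopping rule will keep all rates nonnegative.

We track two families of statistics. The first is
$$A=\frac1{|U|}\sum_{u\in U\setminus J}\ \prod_{x\in J}P_{ux}\prod_{e\in Q}B_{e+u},$$
where $J\subseteq U_i$, $1\le|J|\le4$, and $Q$ is a set of pairs of $K_n-\Gamma$ inside $J$. We also include $A_e$, the case $J=e$, $Q=\{e\}$, $U=[n]$ with the $u$th term multiplied by $W_{e+u}$. By (A) and the definition of a profile, all these statistics start at $1+O(n^{-\zeta})$.

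The second family, for $T\in\mathcal A_0\setminus\mathcal I$ and $s\ge1$, is
$$Z_{T,s}=\sum_{\mathcal E\ni T,\ |\mathcal E\setminus\mathcal I|=s+1}\ \prod_{T'\in\mathcal E\setminus\mathcal I,\ T'\ne T}y_{T'}.$$
Its target value is
$$z_{T,s}(t)=\sum_k\binom{k-1}st^{k-1-s}d_{T,k}.$$
Note that $Z_{T,s}(0)=z_{T,s}(0)$, that $z_{T,s}'=(s+1)z_{T,s+1}$, and that $\rho_T'=z_{T,1}+\xi$.

Stop at time $t_*$, or earlier if some $|A-1|\ge\xi$, some $Z_{T,s}\ge z_{T,s}+\xi$, or a bound in (B) fails for $\mathcal I$. Here $\lambda=O(p^{-3})$ is an upper bound for all $nr_T$.

Before stopping, the discard rate is $(1+\xi-A_e)/\pi\in[0,2\xi/\pi]$, and $h_T\le Z_{T,1}\le\rho_T'$. So the rates are nonnegative. Also $h_T=O(1)$, and every nonzero $y_T$ is $\Omega(1/n)$. Hence each transition sets only $O(n)$ of the $y_T$ to zero.

**Product rule.** Let $M$ be a product of boundedly many distinct variables $P_e$ and $B_T$, where each triple $T$ that occurs contains one of the pairs $e$ that occur. Before stopping, $M$ grows between jumps at relative rate $O(1/p)$, jumps only to zero, and has drift $O(n^{-1/2})M$.

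Indeed, while $M\ne0$, each factor is killed at exactly its relative growth rate. So the only drift comes from transitions that kill two factors at once. By (B2) and (B3) there are $O(n^{1/10})$ of these, each of rate $\widetilde O(1/n)$.

**Lemma 8.** With probability $1-n^{-\omega(1)}$, the process reaches $t_*$ without meeting another stopping condition.

*Proof.* We can couple $\mathcal I$ inside the random set $\mathcal R$ of (B). This handles the bounds in (B).

Each statistic $A$ has drift $O(n^{-1/2})$. By (B2), its jumps are $\widetilde O(n^{-\zeta})$. The sum of rate times jump size over all transitions is $O(1/p)$, so its predictable quadratic variation is $\widetilde O(n^{-\zeta})$. Freedman's inequality gives $|A-1|\le n^{-\zeta/3}<\xi$ throughout.

If $T$ is chosen, freeze $Z_{T,s}$ at its previous value. Ignoring this one transition changes the drift by $\widetilde O(1/n)$. Existing terms obey the product rule. A new term arises only when one of the $s+1$ triples in a term of $Z_{T,s+1}$ is chosen. So the drift of $Z_{T,s}$ is at most
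$$(s+1)Z_{T,s+1}+O(n^{-1/2}).$$

Each term has size $\widetilde O(n^{-s})$. A transition affects $O(n^{s-9/10})$ terms, as follows.

- Choosing $T^*$ creates at most $n^{s-9/10}$ terms, by (B1).
- If $s\ge2$, each of the $O(n)$ variables $y_{T'}$ set to zero lies in at most $n^{s-1-9/10}$ terms, by (B1).
- If $s=1$, a lost term $y_{T'}$ either has $T'$ containing one of at most three given pairs, or has $T'\sim T^*$. There are $O(n^{1/10})$ such terms, by (B2) and (B3).

So the jumps and the predictable quadratic variation are $\widetilde O(n^{-9/10})$. By Freedman's inequality, the martingale part of $Z_{T,s}$ stays below $n^{-1/4}$. Downward induction on $s$ gives $Z_{T,s}\le z_{T,s}+O(n^{-1/4})$. A union bound over polynomially many statistics finishes the proof. ∎

### 5.3 Completing the system

To check (C1), let $x_T$ indicate that $T$ has been chosen, and let $x_e$ indicate that $e$ has been discarded. We may assume that the members of $\mathcal T\cup E$ are edge-disjoint. For bounded $|\mathcal T|+|E|$, consider
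$$\Pi=\prod_{T\in\mathcal T}\big(x_T+(1-t)y_T\big)\prod_{e\in E}\big(x_e+(p+2\xi(1-t))P_e\big).$$
The variable $x_T$ jumps at rate $y_T$, and $x_e$ jumps at rate at most $2\xi P_e$. No two of these variables jump together. Their contributions to the drift are cancelled by the derivatives of the factors $1-t$.

After expanding, the product rule shows that $\Pi$ has drift at most $O(n^{-1/2})\Pi$. So its final expectation is at most $2\Pi(0)$. At time $t_*$, the event in (C1) implies $\Pi\ge1$.

This proves (C1) for each fixed size, with $C$ independent of that size. It therefore holds up to some slowly growing size. Larger collections are covered by the term $n^{-\omega(1)}$, on passing to a subcollection.

For (C2), fix $q>0$ with $qe^{\rho_T(t_*)}\le1$ for all $T$. Put each triangle $T$ of $G$ into $\mathcal A$ independently with probability $qB_T$.

The discarded pairs are dominated by a binomial random graph of density $2p^5$. So with high probability each vertex has $O(p^5|U|)$ discarded pairs into each $U$. The degree condition now follows from the statistics with $|J|=1$.

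The extension count for $Q$ has conditional mean
$$p^{v(Q)}q^{|Q|}|U|A+O(p^5|U|),$$
and is a sum of independent indicators. Chernoff's bound gives (C2).

Thus with high probability $\mathcal I$ extends to a system $S$ of girth greater than $g$, and $|S\setminus\mathcal I|=O(pn^2)$.

To locate $W_S$, fix one of the $8^n$ boxes made of cells. Let $c_T\in[0,1]$ be the integral of $\chi_T$ over it. The sum
$$\sum_Tc_T\big(x_T+(1-t)y_T\big)$$
has drift $O(n^{3/2})$, jumps $\widetilde O(1)$ and predictable quadratic variation $\widetilde O(n^2)$. So it changes by at most $n^{1.9}$, except with probability $e^{-n^{3/2}}$. At time $t_*$ its $y$-part is $O(pn^2)$. A union bound gives $\|W_S-W\|_\square=o(1)$ with high probability.

### 5.4 Counting the outcomes

Put $m=n^2/6$. Before stopping, the total rate of choosing triples is
$$R=\sum_Ty_T=\tfrac13\sum_eP_eA_e=(1+o(1))m.$$

Let $t_T$ be the time at which $T$ is chosen, and put $\Upsilon=\sum_{T\in\mathcal I}\log(nr_T(t_T))$. By the product rule and Lemma 8, the expected rate of choosing $T\in\mathcal A_0$ is $(1+o(1))W_T/n$, uniformly in time. Hence
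$$\mathbb E\Upsilon=\sum_{T\in\mathcal A_0}\frac{W_T}n\int_0^{t_*}\big(\log W_T-3\log\pi+\rho_T\big)\,dt+o(m)\le m\big(3+\Phi_g(W)+o(1)\big).$$
For the inequality we used (A) and the identity
$$\sum_T\frac{W_T}n\sum_k\frac{d_{T,k}}k=\sum_{\mathcal E}\prod_{T\in\mathcal E}\frac{W_T}n.$$

Fix $\varepsilon>0$. Call a run *successful* if the conclusions of §5.3 hold and $\Upsilon\le m(3+\Phi_g(W)+\varepsilon)$. Since always $\Upsilon\ge-O(m)$, Markov's inequality shows that a run is successful with probability $\Omega_\varepsilon(1)$.

For a fixed Steiner triple system $S$, define
$$\Psi_S(t)=1[\mathcal I\subseteq S]\,(1-t)^{|S\setminus\mathcal I|}\exp\Big(\int_0^tR\Big)\prod_{T\in\mathcal I}r_T(t_T)^{-1}.$$
It starts at 1, and its drift is
$$\frac{\Psi_S}{1-t}\sum_{T\in S\setminus\mathcal I}\Big(\frac{y_T}{r_T}-1\Big)\le0.$$
So it is a nonnegative supermartingale. On a successful run with $\mathcal I\subseteq S$,
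$$\log\Psi_S(t_*)=m+m\log n-\Upsilon+o(m)\ge m\big(\log n-2-\Phi_g(W)-2\varepsilon\big).$$
Each $S$ therefore accounts for at most $\exp(-m(\log n-2-\Phi_g(W)-2\varepsilon))$ of the success probability. Since $\varepsilon$ was arbitrary, Theorem 1 follows. ∎

## 6. Proof of Theorem 3

We construct a profile with $\Phi_g(W)\le a_g-(cg)^g$. Theorem 1 for this profile gives the first assertion. Comparing with the upper bound of Theorem 1 for the profile $1$ gives the second.

The *grid* is the system formed by the rows and columns of a $3\times3$ array. A linear triple system with six triples and all degrees two is dual to a cubic graph on six vertices. There are two such graphs: $K_{3,3}$, which gives the grid, and the triangular prism. We call the second system the *prism*.

**Lemma 9.** There is a symmetric step function $f$, with $|f|\le2$ and zero two-variable marginals, such that $t(\mathrm{prism},f)=0$ and $t(\mathrm{grid},f)<0$.

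*Proof.* Let $\Omega=\Omega_1\sqcup\Omega_2\sqcup\Omega_3$, where $\Omega_1,\Omega_2$ are copies of $[4]$ and $\Omega_3=\binom{[4]}2$. For $i\in\Omega_1$, $j\in\Omega_2$ and $z\in\Omega_3$, put
$$h(i,j,z)=\operatorname{sgn}(j-i)\,1[z=\{i,j\}].$$
Extend $h$ symmetrically, with value zero unless its arguments lie in three different parts.

On $\mathbb Z_3\times\Omega$, identified with 42 equal intervals, define
$$f\big((s_1,b_1),(s_2,b_2),(s_3,b_3)\big)=2\cos\frac{2\pi(s_1+s_2+s_3)}3\cdot h(b_1,b_2,b_3).$$
Its two-variable marginals vanish.

Expand each cosine into two characters. For a system with all degrees two, the average over $\mathbb Z_3$ then counts the proper 2-colourings of the dual graph. This number is 0 for the prism and 2 for the grid.

It remains to evaluate $h$ on the grid. A nonzero term assigns the three parts to the nine vertices according to a Latin square of order 3. There are 12 such squares, all equivalent under row and column permutations. For each, we can write the rows as $(x_a,y_a,z_a)$ and the columns as $(x_{a+1},y_{a-1},z_a)$, with $a\in\mathbb Z_3$.

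Summing over the $z_a$ leaves
$$\sum_{x,y\in[4]^3}\ \prod_{a\in\mathbb Z_3}\Big(1[x_a=x_{a+1},\,y_a=y_{a-1}]-1[x_a=y_{a-1},\,y_a=x_{a+1}]\Big).$$
Taking the second indicator zero, one, two or three times leaves respectively 2, 1, 2 or 3 free variables. So the sum is $16-3\cdot4+3\cdot16-64=-12$. Hence $t(\mathrm{grid},f)=-288/14^9$. ∎

Let $a_g'$ be the part of the sum $a_g$ coming from configurations that contain a grid.

**Lemma 10.** There is $C\ge2$ such that $C^{-g}g^g\le a_g'\le a_g\le C^gg^g$ for all $g\ge14$.

*Proof.* There are at most $j^{3j}/(j-2)!$ systems of $j-2$ triples on $[j]$. Dividing by $j!$ and summing over $j\le g$ gives the upper bound.

For the lower bound, start with a grid on $v_1,\dots,v_9$, in which the *marked* vertices $v_6,\dots,v_9$ form a $2\times2$ subarray. For $10\le i\le g-1$, add a vertex $v_i$ and a triple
$$E_i=\{v_{\sigma(i)},v_{i-4},v_i\},$$
where $\sigma(i)<i-4$ and the pair $v_{\sigma(i)}v_{i-4}$ is not yet covered. At most four earlier vertices are excluded, so there are at least $i-9$ choices.

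Finally add a vertex $u$ and the triples $\{u,v_{g-1},v_{g-2}\}$ and $\{u,v_{g-3},v_{g-4}\}$. The result $F$ is linear, with $g$ vertices and $g-2$ triples.

*$F$ is an Erdős configuration.* Let $F'\subseteq F$ be minimal with $e(F')\ge2$ and $v(F')\le e(F')+2$. By linearity and minimality, it has minimum degree at least two.

If $F'$ omitted $u$, its last vertex $v_i$ with $i\ge10$ would have degree at most one. So $F'$ would lie in the grid, and would be the whole grid. This is impossible, since the grid has $v-e=3$. Hence $F'$ contains both final triples.

Let $s$ count the vertices $v_i$ of $F'$ with $i\ge10$ and $E_i\notin F'$. Let $d$ be the number of grid vertices in $F'$ minus the number of grid triples in $F'$. Then $v(F')-e(F')=d+s-1$, so $d+s\le3$.

Suppose $F'$ contains $j$ marked vertices. Following the four disjoint chains $v_i,v_{i-4},v_{i-8},\dots$ from the last four vertices shows that $s\ge4-j$.

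If $F'$ contains $a$ rows and $b$ columns, then
$$d=4-(2-a)(2-b)+\#\{\text{grid vertices of }F'\text{ on none of these lines}\}.$$
When $a,b\le1$, the quantity $4-(2-a)(2-b)$ is 0, 2 or 3, and is at least the number of marked vertices on these lines. In every other case except $a=b=3$, it is at least 4. So $d\ge j$ unless $a=b=3$.

Since $d\ge j$ would give $d+s\ge4$, the system $F'$ contains the whole grid. Then $s=0$, and the four chains force $F'=F$.

*Counting.* There are at least $(g-10)!\,g!$ ways to choose $\sigma$ and label the vertices by $[g]$. Each labelled system arises at most $g^{10}2^g$ times. Indeed, specify $u$, the last four vertices and $v_1,\dots,v_5$, and then remove vertices in reverse order. At each step $E_i$ is the only remaining triple through $v_i$, which leaves two options for $v_{i-4}$.

Hence $a_g'\ge(g-10)!/(g^{10}2^g)$. ∎

Now take $W=1+\varepsilon f$ with $\varepsilon=C^{-3g}$. This is a profile, and $\operatorname{Ent}(W)\le4\varepsilon^2$. For $F\in\mathcal F_g$,
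$$t(F,W)=1+\sum_{\emptyset\ne F'\subseteq F}\varepsilon^{e(F')}\,t(F',f).$$
A term vanishes if $F'$ has a vertex of degree one.

A proper subsystem $F'$ with minimum degree at least two satisfies $e(F')+3\le v(F')\le3e(F')/2$. So it has at least six triples, and if it has exactly six it is a grid or a prism.

The finitely many $F$ with at most six triples contribute $O(\varepsilon^4)$. For any $F$, the terms with at least seven triples total $O((g\varepsilon)^7)$. Therefore, with absolute implied constants,
$$\Phi_g(W)-a_g\le O(\varepsilon^2)-\frac{288}{14^9}\,\varepsilon^6a_g'+O\big((g\varepsilon)^7a_g\big).$$
By Lemma 10, the negative term dominates both others as $g\to\infty$. Its size is $\Omega(C^{-19g}g^g)$, which proves Theorem 3. ∎

## 7. Proof of Theorem 4

Here $N=n^2/2$ and $k=e(H)$. Let $I$ be the infimum in the theorem.

**Upper bound.** Let $\mathcal S_m$ be the family of $H$-free graphs with $m$ edges. The probability in question is
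$$\sum_m|\mathcal S_m|\,p^m(1-p)^{\binom n2-m}.$$
By monotonicity, the terms with $m\le2Np$ make up at least half of this sum. Take the largest of them, and pass to a subsequence on which $m/(Np)\to\alpha$.

If $\alpha=0$, this term is at most $e^{-(1+o(1))Np}$. This suffices, because $W=0$ shows that $I\le1$.

Otherwise (3) holds by strict 2-balancedness. Comparison with the term $m=0$ gives the required lower bound on $|\mathcal S_m|$. Apply Proposition 6 with $K=1/\alpha$. The negative logarithm of our term is at least
$$Np\Big(\int\varphi(\alpha w)+\frac{2c^{k-1}}{|\operatorname{Aut}H|}\,t(H,(\alpha w)\wedge1)-o(1)\Big).$$
Since $\varphi(x)\ge\varphi(x\wedge1)$, this is at least $Np(I-o(1))$.

**Lower bound.** Fix $W$, and let $W_T$ be its average over the cell of the pair $T$. Put $p'=-\log(1-p)\sim p$. Adding each absent edge at rate $p'$ for one unit of time produces $G(n,p)$.

We compare this with a process $\mathcal I$ that adds $T$ at rate $y_T$, starting from $y_T=p'W_T$. Define $\sim$ and $h_T$ as in §5.2, with the copies of $H$ as conflicts. When $T^*$ is added, set $y_{T^*}=0$, and set $y_T=0$ for all $T\sim T^*$. Between jumps let $y_T'=h_Ty_T$, except that $y_T$ stops growing when it reaches $p'$.

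The output is $H$-free and is dominated by $G(n,p)$. So $-\log\mathbb P(G(n,p)\text{ is }H\text{-free})$ is at most the relative entropy of our process with respect to the first. By the standard formula for jump processes, this is at most
$$\int_0^1\mathbb E\sum_Tp'\varphi(y_T/p')\,dt.\tag{12}$$
The drift of the summand $p'\varphi(y_T/p')$ is
$$h_Ty_T+y_T^2\big(1-\log(y_T/p')\big)\le h_Ty_T+p'^2.\tag{13}$$

Summing over copies $\mathcal E$ of $H$, put
$$Z_s(t)=\mathbb E\sum_{|\mathcal E\setminus\mathcal I|=s}\ \prod_{T\in\mathcal E\setminus\mathcal I}y_T.$$
A product has positive drift only through transitions that kill two of its factors. Therefore
$$Z_s'\le(s+1)Z_{s+1}+O(\Xi),\qquad\Xi=\sum p^{|\mathcal E\cup\mathcal E_1\cup\mathcal E_2|}.$$
The last sum is over triples of copies with distinct edges
$$T\in(\mathcal E\cap\mathcal E_1)\setminus\mathcal E_2,\qquad T'\in(\mathcal E\cap\mathcal E_2)\setminus\mathcal E_1,\qquad T^*\in\mathcal E_1\cap\mathcal E_2.$$

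We claim that $\Xi=o(Np)$. The copy $\mathcal E$ contributes $O(Np)$. By strict 2-balancedness, each further copy contributes a factor $O(1)$. This factor is $o(1)$ if the copy shares at least three vertices with the previous union and is not contained in it.

In the only remaining case, $\mathcal E$ and $\mathcal E_1$ meet just in $T$ and its ends, and $\mathcal E_2\subseteq(\mathcal E\cup\mathcal E_1)-T$ has edges on both sides. Strictly 2-balanced graphs are 2-connected, so $\mathcal E_2$ contains both ends of $T$.

Each side of $\mathcal E_2$, together with $T$, is a subgraph of $H$. So a side with $a$ vertices outside $T$ has at most $m_2(H)a$ edges. Adding the two sides gives
$$k\le m_2(H)(v(H)-2)=k-1,$$
a contradiction. This proves the claim.

Put $\mu=Z_k(0)=(t(H,W)+o(1))\,n^{v(H)}p^k/|\operatorname{Aut}H|$. Downward induction gives $Z_s(t)\le\binom kst^{k-s}\mu+o(Np)$. Hence
$$\mathbb E\sum_Th_Ty_T\le2Z_2\le k(k-1)t^{k-2}\mu+o(Np).$$
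Integrating (13) twice, and using Jensen's inequality at time 0, bounds (12) by
$$Np\int\varphi(W)+\mu+o(Np).$$
Taking the infimum over $W$ completes the proof. ∎
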